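\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\io}{\int_\Omega}
\newcommand{\ita}{\int_0^\tau}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\curl}{curl}

\title{Logarithmically enhanced heat conduction\\ and density-dependent bulk viscosity:\\
Global smooth solutions for large data in a two-dimensional compressible
Navier--Stokes--Fourier system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
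\maketitle

\begin{abstract}
\noindent\textbf{Abstract.}
We study the equations of a viscous, heat-conducting ideal gas with the viscosity law of Vaigant and Kazhikhov,
\[
\left\{\begin{aligned}
\rho_t+\nabla\cdot(\rho u)&=0,\\
\rho\big(u_t+(u\cdot\nabla)u\big)+\nabla(\rho\theta)&=\mu\Delta u+\nabla\big((\mu+\rho^\beta)\nabla\cdot u\big),\\
c_v\rho(\theta_t+u\cdot\nabla\theta)+\rho\theta\,\nabla\cdot u&=\nabla\cdot\big(\kappa(\theta)\nabla\theta\big)+2\mu|\nabla^su|^2+\rho^\beta(\nabla\cdot u)^2,
\end{aligned}\right.
\]
on the two-dimensional torus. Suppose that $\kappa$ is smooth, positive and nondecreasing, and that for some $s>2$
\[
\liminf_{\xi\to\infty}\frac{\kappa(\xi)}{\ln^s\xi}>0\qquad\text{and}\qquad\beta>\max\Big\{1,\,2-\frac s4\Big\}.
\]
We prove that all smooth initial data with positive density and temperature give rise to a unique global smooth solution. Neither smallness nor symmetry is required. In particular, this holds for $\kappa(\theta)=\theta^b$ with any $b>0$ and any $\beta>1$.
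\end{abstract}

\section{Introduction}\label{sec1}
The motion of a viscous ideal gas that conducts heat is governed by the Navier--Stokes--Fourier equations. If the shear viscosity is a constant $\mu>0$ and the second viscosity coefficient obeys the law $\lambda(\rho)=\rho^\beta$ of Vaigant and Kazhikhov (\cite{VK}), they read
\begin{equation}\label{sys}
\left\{\begin{aligned}
\rho_t+\nabla\cdot(\rho u)&=0,\\
\rho\big(u_t+(u\cdot\nabla)u\big)+\nabla(\rho\theta)&=\mu\Delta u+\nabla\big((\mu+\rho^\beta)\nabla\cdot u\big),\\
c_v\rho(\theta_t+u\cdot\nabla\theta)+\rho\theta\,\nabla\cdot u&=\nabla\cdot\big(\kappa(\theta)\nabla\theta\big)+2\mu|\nabla^su|^2+\rho^\beta(\nabla\cdot u)^2,\\
(\rho,u,\theta)(\cdot,0)&=(\rho_0,u_0,\theta_0).
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the absolute temperature $\theta$. Moreover, $\nabla^su$ is the symmetric part of $\nabla u$, $c_v>0$ is the specific heat and $\kappa$ is the heat conductivity. The gas constant has been absorbed in the unit of temperature. We pose \eqref{sys} on $\Omega:=\mathbb R^2/\mathbb Z^2$.

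Local smooth solutions of the Navier--Stokes--Fourier equations have been available since the work of Nash (\cite{Nash}), and it is a basic question whether they persist for large data. In one space dimension, with constant viscosity, they do, both for constant $\kappa$ (\cite{KS}) and for $\kappa(\theta)=\theta^b$ (\cite{PZ}). In higher dimensions, results on global regular solutions require closeness to an equilibrium (\cite{MN}), small energy (\cite{HL18}, see also \cite{Hoff}), or a symmetry which makes the problem essentially one-dimensional (\cite{Jiang}). For general large data, weak solutions have been constructed for modified pressure laws and rapidly growing conductivities (\cite{Fei,BD}).

\textbf{Large data in the plane.} Much more is known for barotropic flows, for which the third equation is dropped and the pressure is $\rho^\gamma$. Vaigant and Kazhikhov (\cite{VK}) proved global existence of smooth planar solutions for arbitrarily large data when $\beta>3$. Their result was extended in several directions (\cite{Per,JWX}), and Huang and Li (\cite{HL16}) lowered the threshold to $\beta>\frac43$; see \cite{FLL} for bounded domains. This is the widest range for non-symmetric data that is known to us. We are not aware of a corresponding result for the heat-conducting system \eqref{sys}, for any choice of $\beta$ and $\kappa$.

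Two obstacles separate \eqref{sys} from the barotropic case. First, the barotropic theory starts from the bound for $\int_0^T\!\io|\nabla u|^2$ contained in the energy inequality. In \eqref{sys}, dissipated kinetic energy becomes heat, which the pressure can turn into kinetic energy again, so that conservation of energy gives no such bound. Second, the usual estimate for $\io|\nabla u|^2$ involves the time derivative of the pressure, and hence $\nabla\cdot(\kappa(\theta)\nabla\theta)$, multiplied by a function of $\rho$. Integrating by parts would produce $\nabla\rho$, about which nothing is known at that stage.

Our way around the first obstacle comes from the theory of chemotaxis-fluid systems. Winkler (\cite{Win22}) observed that in such systems a very weak enhancement of diffusion, effective only at large cell densities, can prevent blow-up. Black (\cite{Black}) carried this over to planar Navier--Stokes flows. He obtained control of the fluid dissipation by combining a logarithmic testing procedure with the Trudinger--Moser inequality, and then built an energy-like functional on this basis. We show that the same strategy applies to \eqref{sys}, with the temperature in the role of the cell density.

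\textbf{Main results.} Throughout, the initial data are assumed to satisfy
\begin{equation}\label{init}
\rho_0,\theta_0\in C^\infty(\Omega),\qquad u_0\in C^\infty(\Omega;\mathbb R^2),\qquad \rho_0>0\ \text{ and }\ \theta_0>0\ \text{ in }\Omega.
\end{equation}

\begin{theorem}\label{thm}
Let $\mu>0$ and $c_v>0$, and let $\kappa\in C^\infty((0,\infty))$ be positive and nondecreasing. Assume that for some $s>2$
\begin{equation}\label{hyp}
\liminf_{\xi\to\infty}\frac{\kappa(\xi)}{\ln^s\xi}>0\qquad\text{and}\qquad\beta>\max\Big\{1,\,2-\frac s4\Big\}.
\end{equation}
Then for all $(\rho_0,u_0,\theta_0)$ fulfilling \eqref{init}, the problem \eqref{sys} has exactly one solution
\[
(\rho,u,\theta)\in C^\infty\big(\Omega\times[0,\infty);(0,\infty)\times\mathbb R^2\times(0,\infty)\big).
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $\mu>0$, $c_v>0$ and $\kappa(\theta)=\kappa_0+\kappa_1\theta^b$ with $\kappa_0\ge0$, $\kappa_1>0$ and $b>0$. Then for every $\beta>1$ and all data fulfilling \eqref{init}, the problem \eqref{sys} has a unique global smooth solution with positive density and temperature.
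\end{corollary}

Thus no vacuum, no concentration of mass and no hot spot can form in finite time. The range $\beta>1$ is larger than the barotropic range $\beta>\frac43$ of \cite{HL16}, and it is reached already for $\kappa(\theta)=\ln^4(e+\theta)$. We stress that constant conductivities are not covered, and that our bounds may grow with time.

\textbf{From mild enhancement to a bound for the density.} In Section~\ref{sec2} we test the temperature equation with a negative power of a logarithm. The Trudinger--Moser inequality compensates for the missing lower bound on $\rho$, and the growth of $\kappa$ absorbs the work of the pressure at high temperatures. This restores the bound for $\int_0^T\!\io|\nabla u|^2$. The argument is modeled on \cite[Section~2]{Black}. Decreasing test functions are classical for heat equations with integrable sources (\cite{BG,Fei}), and logarithmic corrections of the entropy were recently used in thermoviscoelasticity (\cite{Win26}).

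In Section~\ref{sec3} we avoid the second obstacle by working one level higher. We use Hoff's material derivatives $\dot u,\dot\theta$ and the effective viscous flux $G$ (\cite{Hoff}), and consider
\[
\F=\io\rho|\dot u|^2-4\io G\det\nabla u+b_1\Big(\io|\nabla K|^2-2\io QK\Big)+b_2\,a^2(R+\ln a).
\]
Here $K$ is a primitive of $\kappa$ evaluated at $\theta$, $Q$ is the heat source, $a$ is integrable in time, and $R$ is essentially the maximum of the density. We show that $(\ln\F)'\le C(\eps)R^{1+\eps}a+Ca\ln\F$, and it is essential that the last constant does not depend on $R$. Several ingredients have precedents. Tracking powers of $R$ and exploiting the Jacobian structure are features of \cite{Per,HL16}, logarithmic inequalities near vacuum go back to \cite{Des}, and corrections similar to our two mixed terms occur in \cite{LSZ} and \cite{WZ}.

A second functional (Section~\ref{sec4}) then bounds $\int_0^T\|G\|_{W^{1,2}(\Omega)}$ by a power of $R$ below $R^\beta$. A scale-invariant interpolation upgrades this to $\int_0^T\|G\|_{L^\infty(\Omega)}$ at the price of a factor $R^\eps$, and a bound for $R$ follows (Section~\ref{sec5}). This step replaces the commutator estimates of \cite{VK,HL16} and is responsible for the range $\beta>1$. Section~\ref{sec6} supplies the higher-order estimates.

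\section{Local solutions and basic estimates}\label{sec2}
From now on the assumptions of Theorem~\ref{thm} are in force. We write $\|\cdot\|_p$ and $\|\cdot\|_{n,p}$ for the norms of $L^p(\Omega)$ and $W^{n,p}(\Omega)$, and we sum over repeated indices. Replacing $s$ by $\min\{s,4\}$ does not affect \eqref{hyp}, so we assume $s\in(2,4]$. We fix $\delta\in(0,\min\{1,s-2\})$ so small that
\begin{equation}\label{sigma}
\sigma:=1-\frac s4+\frac\delta2\quad\text{satisfies}\quad\beta>1+\sigma,
\end{equation}
and we let
\begin{equation}\label{km}
k:=2+\delta\in(2,3),\qquad m:=s-2-\delta>0,\qquad\text{so that}\quad k-m=4\sigma.
\end{equation}

\begin{lemma}\label{lem:loc}
There exist $T_{\max}\in(0,\infty]$ and a unique smooth solution of \eqref{sys} in $\Omega\times[0,T_{\max})$ with $\rho>0$ and $\theta>0$, such that if $T_{\max}<\infty$, then
\begin{equation}\label{ext}
\limsup_{t\nearrow T_{\max}}\Big(\|(\rho,u,\theta)(\cdot,t)\|_{3,2}+\|\rho^{-1}(\cdot,t)\|_\infty+\|\theta^{-1}(\cdot,t)\|_\infty\Big)=\infty.
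\end{equation}
\end{lemma}

\begin{proof}
This is the classical local theory of symmetric hyperbolic-parabolic systems in $W^{n,2}$, $n\ge3$ (\cite{VH,Kaw}, see also \cite{MN}), whose energy method applies without change on the torus. The life span is bounded from below in terms of the quantity in \eqref{ext}. Since $W^{3,2}(\Omega)\hookrightarrow W^{1,\infty}(\Omega)$, the usual Moser-type estimates propagate all higher norms as long as this quantity stays bounded.
\end{proof}

We fix a finite $T\in(0,T_{\max}]$. Positive constants $C,C_1,\dots$ may depend on $T$, $\delta$, the coefficients and the initial data, and $C$ may change from line to line. For $\dot f:=f_t+u\cdot\nabla f$ and $d:=\nabla\cdot u$ we have
\[
\ddt\io f=\io(\dot f+fd)\qquad\text{and}\qquad\ddt\io\rho f=\io\rho\dot f.
\]
We further let $\nabla^\perp:=(-\partial_2,\partial_1)$ and
\begin{gather*}
\omega:=\curl u=\partial_1u_2-\partial_2u_1,\qquad J:=\det\nabla u,\qquad P:=\rho\theta,\qquad\nu:=2\mu+\rho^\beta,\\
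G:=\nu d-P,\qquad K:=e^2+\int_0^\theta\kappa(\xi)\,\mathrm d\xi,\qquad\ell:=\ln(e+\theta).
\end{gather*}
Since $\Delta u=\nabla d+\nabla^\perp\omega$ and $2|\nabla^su|^2=\omega^2+2d^2-4J$, the system \eqref{sys} becomes $\dot\rho=-\rho d$ and
\begin{align}
\rho\dot u&=\nabla G+\mu\nabla^\perp\omega,\label{mom}\\
c_v\rho\dot\theta&=\Delta K+Q,\qquad Q:=2\mu|\nabla^su|^2+\rho^\beta d^2-Pd=\mu\omega^2+Gd-4\mu J.\label{heat}
\end{align}
From $2|\nabla^su|^2\ge d^2$ and $\beta>1$ we obtain the pointwise inequalities
\begin{equation}\label{pw}
Q\ge\frac\nu2d^2-Pd\ge-\frac{P^2}{2\nu}\qquad\text{and}\qquad\rho\le\rho\ln(e+\rho)\le C\nu.
\end{equation}

The conservation laws, the entropy balance and the minimum principle give the following.

\begin{lemma}\label{lem:basic}
Let $M:=\io\rho_0$. There is $C>0$ such that
\begin{equation}\label{basic}
\io\rho=M\qquad\text{and}\qquad\io\rho|u|^2+\io\rho\theta+\io\rho\ln(e+\rho)\le C\qquad\text{on }(0,T),
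\end{equation}
and such that in $\Omega\times(0,T)$
\begin{equation}\label{Kprop}
\theta\ge\frac1C,\qquad\kappa(\theta)\ge\frac1C\qquad\text{and}\qquad e^2+\frac1C\,\theta\ell^s\le K\le C\theta\kappa(\theta).
\end{equation}
\end{lemma}

\begin{proof}
Conservation of mass is clear. Testing \eqref{mom} with $u$ gives
\begin{equation}\label{kin}
\frac12\ddt\io\rho|u|^2=-\io(\mu\omega^2+Gd).
\end{equation}
As $\io J=0$, this and \eqref{heat} show that $\io(\frac12\rho|u|^2+c_v\rho\theta)$ is constant. Moreover,
\[
\ddt\io\rho(c_v\ln\theta-\ln\rho)=\io\frac{\kappa(\theta)|\nabla\theta|^2}{\theta^2}+\io\frac{2\mu|\nabla^su|^2+\rho^\beta d^2}{\theta}\ge0,
\]
so that $\io\rho\ln\rho\le C+c_v\io\rho\theta\le C$. This proves \eqref{basic}.

At a spatial minimum of $\theta$ we have $\nabla\theta=0$ and $\Delta K\ge0$, and hence $\theta_t\ge-C\theta^2$ by \eqref{heat} and \eqref{pw}. ODE comparison yields $\theta\ge(\|\theta_0^{-1}\|_\infty+CT)^{-1}$. The remaining claims follow from this, \eqref{hyp} and the monotonicity of $\kappa$, which entails $\frac\theta2\kappa(\frac\theta2)\le K-e^2\le\theta\kappa(\theta)$.
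\end{proof}

We will use the Trudinger--Moser inequality in two dual forms.

\begin{lemma}\label{lem:TM}
There is $C>0$ such that for all $\psi\in W^{1,2}(\Omega)$ and all nonnegative $f\in L^2(\Omega)$,
\begin{equation}\label{TM1}
\io f\psi^2\le C\|\psi\|_{1,2}^2\Big(1+\io f\ln(e+f)\Big),
\end{equation}
and
\begin{equation}\label{TM2}
\io f\psi^2\le CN\|\psi\|_{1,2}^2\ln\big(e+\|f\|_2^2\big)\qquad\text{whenever }N\ge\max\{1,\|f\|_1\}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\|\psi\|_{1,2}=1$ and $f\not\equiv0$. By \cite{Tru}, $\io e^{\alpha\psi^2}\le C$ with constants $\alpha,C>0$ independent of $\psi$. Applying $xy\le x\ln(e+x)+e^y$ to $x=f$ and $y=\alpha\psi^2$ gives \eqref{TM1}. By Jensen's inequality and the monotonicity of $x\mapsto x\ln(e+\|f\|_2^2/x)$,
\[
\io f\ln(e+f)\le\|f\|_1\ln\Big(e+\frac{\|f\|_2^2}{\|f\|_1}\Big)\le N\ln\big(e+\|f\|_2^2\big),
\]
whence \eqref{TM2}.
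\end{proof}

As in \cite[Section~3]{Black}, mean values are controlled on sublevel sets of definite measure.

\begin{lemma}\label{lem:poin}
There are $\theta^*>0$ and $C>0$ such that for each $t\in(0,T)$, both for $S=\{\theta(\cdot,t)\le\theta^*\}$ and for $S=\{\rho(\cdot,t)\le2M\}$, we have
\[
\|\psi\|_{1,2}^2\le C\io|\nabla\psi|^2+C\int_S\psi^2\qquad\text{for all }\psi\in W^{1,2}(\Omega).
\]
\end{lemma}

\begin{proof}
The mean value $\overline\psi$ satisfies $|S|^{1/2}|\overline\psi|\le\|\psi\|_{L^2(S)}+\|\psi-\overline\psi\|_2$. By the Poincar\'e inequality it therefore suffices to bound $|S|$ from below. For the second set, $|S|\ge\frac12$ by Chebyshev's inequality. For the first, \eqref{basic} lets us fix $\theta^*$ such that $\int_{\{\theta>\theta^*\}}\rho\le\frac M2$. Then for all $\xi>0$
\[
\frac M2\le\int_S\rho\le\xi|S|+\frac{C}{\ln(e+\xi)},
\]
and we conclude by taking $\xi$ large.
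\end{proof}

The next lemma is where the enhancement of heat conduction takes effect. No upper or lower pointwise bound for $\rho$ enters.

\begin{lemma}\label{lem:key}
The function $w:=\big(K\ln^{-1-\delta}K\big)^{1/2}$ satisfies
\[
\int_0^T\|w\|_{1,2}^2+\int_0^T\!\!\io\frac{P^2}{\nu}\,\ell^m\le C.
\]
\end{lemma}

\begin{proof}
Since $\ln K\ge2>1+\delta$, $w$ is a nondecreasing function of $K$. Together with \eqref{Kprop}, direct differentiation shows that
\begin{equation}\label{wprop}
4|\nabla w|^2\le\frac{|\nabla K|^2}{K\ln^{1+\delta}K}\qquad\text{and}\qquad w^2\ge\frac1C\,\theta\ell^{s-1-\delta}=\frac1C\,\theta\ell^{m+1}.
\end{equation}
Regarding $K$ as a function of the temperature, we let $\Phi(\xi):=\int_0^\xi\ln^{-\delta}K$, so that $0\le\Phi(\xi)\le\xi$. Testing \eqref{heat} with $\ln^{-\delta}K\in(0,1)$ and using \eqref{pw}, we find
\begin{equation}\label{key1}
c_v\ddt\io\rho\Phi(\theta)=\delta\io\frac{|\nabla K|^2}{K\ln^{1+\delta}K}+\io\frac{Q}{\ln^\delta K}\ge4\delta\io|\nabla w|^2-\frac12\io\frac{P^2}\nu.
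\end{equation}
Let $f:=\frac{\rho^2\theta}{\nu\ell}$. By \eqref{pw} we have $f\le C\rho\theta$, hence $\ln(e+f)\le C\ell\ln(e+\rho)$, and therefore
\[
f\ln(e+f)\le C\,\frac{\rho\ln(e+\rho)}\nu\,\rho\theta\le C\rho\theta.
\]
Since $w\le C$ on $\{\theta\le\theta^*\}$, we infer from \eqref{wprop}, \eqref{TM1}, \eqref{basic} and Lemma~\ref{lem:poin} that
\begin{equation}\label{key2}
\io\frac{P^2}\nu\ell^m\le C\io fw^2\le C\|w\|_{1,2}^2\le C_1\io|\nabla w|^2+C_1.
\end{equation}
As $m>0$, we can fix $\xi_0>0$ with $C_1\ln^{-m}(e+\xi_0)\le4\delta$. Separating large from small temperatures gives
\[
\io\frac{P^2}\nu\le\frac1{\ln^m(e+\xi_0)}\int_{\{\theta>\xi_0\}}\frac{P^2}\nu\ell^m+C\xi_0\io\rho\theta\le4\delta\io|\nabla w|^2+C.
\]
We insert this into \eqref{key1} and integrate in time. Because $0\le\io\rho\Phi(\theta)\le C$, we obtain $\int_0^T\!\io|\nabla w|^2\le C$, and \eqref{key2} completes the proof.
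\end{proof}

This yields the bound on the viscous dissipation. We let
\[
\Pi(t):=e+\io\frac{P^2}\nu\qquad\text{and}\qquad a(t):=\Pi(t)+\io(\mu\omega^2+\nu d^2).
\]

\begin{lemma}\label{lem:a}
We have $\int_0^Ta\le C$.
\end{lemma}

\begin{proof}
By \eqref{kin} and Young's inequality, $\ddt\io\rho|u|^2+\io(\mu\omega^2+\nu d^2)\le\io\frac{P^2}\nu$. Now apply Lemma~\ref{lem:key}.
\end{proof}

\section{Building an energy-like functional}\label{sec3}
We fix an arbitrary $\tau\in(0,T)$ and set
\[
R:=5+\max_{\Omega\times[0,\tau]}\rho.
\]
Up to and including Lemma~\ref{lem:Ginf}, all estimates refer to the interval $(0,\tau)$, and \emph{no constant depends on $\tau$ or $R$}. We write
\[
X_1\lesssim X_2\qquad\text{if for every $\eps>0$ there is $C(\eps)>0$ such that }X_1\le C(\eps)R^\eps X_2.
\]
The quantities to be estimated are
\[
B:=\Big(\io\rho|\dot u|^2\Big)^{1/2}\qquad\text{and}\qquad Y:=B^2+\io|\nabla K|^2+a^2(R+\ln a),
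\]
where $Y\ge Ra^2$ and $Y\ge6e^2>2e^3$. The associated dissipation rates are
\[
\D_1:=\io(\nu\dot d^{\,2}+\mu\dot\omega^2),\qquad\D_2:=\io\rho\kappa(\theta)\dot\theta^2,\qquad\D:=\D_1+\D_2.
\]
Most error terms will be expressed through $q:=|\nabla u|^2+\nu d^2+\frac{P^2}\nu$, which satisfies
\begin{equation}\label{q}
\frac{G^2}\nu+|Gd|+|Q|\le Cq\qquad\text{and}\qquad\io q\le Ca.
\end{equation}
The others contain
\[
\N(u,v):=(\nabla\cdot u)(\nabla\cdot v)-\partial_iu_j\,\partial_jv_i=\det\nabla(u_1,v_2)+\det\nabla(v_1,u_2),\qquad\N(u,u)=2J,
\]
and are handled by Wente's inequality.

\begin{lemma}\label{lem:wente}
There is $C>0$ such that all smooth $g:\Omega\to\mathbb R$ and $v,\tilde v:\Omega\to\mathbb R^2$ satisfy
\[
\Big|\io g\,\N(v,\tilde v)\Big|\le C\|\nabla g\|_2\|\nabla v\|_2\|\nabla\tilde v\|_2.
\]
\end{lemma}

\begin{proof}
For smooth compactly supported functions on $\mathbb R^2$, one has $|\int g\det\nabla(f_1,f_2)|\le C\|\nabla g\|_2\|\nabla f_1\|_2\|\nabla f_2\|_2$ (\cite{Wen,CLMS}). On the torus we may assume that all functions have mean zero. Choose $\chi,\tilde\chi\in C_0^\infty(\mathbb R^2)$ such that the integer translates of $\chi$ sum to $1$ and $\tilde\chi=1$ near the support of $\chi$. The integral equals $\int_{\mathbb R^2}\chi g\,\N(\tilde\chi v,\tilde\chi\tilde v)$, and the claim follows from the Poincar\'e inequality.
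\end{proof}

In the following lemma, the factors $R$ and $\ln Y$ never occur together.

\begin{lemma}\label{lem:q}
We have
\begin{gather}
\|\nabla G\|_2^2+\mu^2\|\nabla\omega\|_2^2\le RB^2,\qquad\|G\|_{1,2}^2\le C(RB^2+a),\qquad\|K\|_{1,2}^2\le CY,\label{ell}\\
\|q\|_2^2\lesssim R(aB^2+a^2+\Pi Y)\le3RaY,\label{q2}\\
\io qK^2\le CaY\ln Y\qquad\text{and}\qquad\Big|\io QK\Big|\le Ca\sqrt{Y\ln Y}.\label{qK}
\end{gather}
\end{lemma}

\begin{proof}
The two summands on the right of \eqref{mom} are orthogonal in $L^2(\Omega)$, which gives the first inequality in \eqref{ell}. The other two follow from Lemma~\ref{lem:poin}, because $G^2\le Cq$ on $\{\rho\le2M\}$ and $K\le C$ on $\{\theta\le\theta^*\}$.

By the Calder\'on--Zygmund estimate $\|\nabla u\|_4\le C(\|d\|_4+\|\omega\|_4)$ and the identity $\nu d=G+P$,
\[
\|q\|_2^2\le C\io\omega^4+C\io\frac{G^4}{\nu^2}+C\io\frac{P^4}{\nu^2}.
\]
Here $\io\omega^4\le C\|\omega\|_2^2\|\nabla\omega\|_2^2\le CRaB^2$. For $\eps\in(0,1)$, the H\"older and Gagliardo--Nirenberg inequalities and $\|G\|_2^2\le CR^\beta a$ give
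\[
\io\frac{G^4}{\nu^2}\le C\Big(\io\frac{G^2}\nu\Big)^{1-\eps}\|G\|_{(2+2\eps)/\eps}^{2+2\eps}\le C(\eps)a^{1-\eps}\|G\|_2^{2\eps}\|G\|_{1,2}^2\le C(\eps)R^{\beta\eps}a(RB^2+a).
\]
For the third integral we let $f:=\frac{P^2}{\nu\ell}$. Then $\ln(e+f)\le C\ell\ln R$. Since $\frac{\rho^2}\nu\le CR$ by \eqref{pw} and $\theta^2\ell\le CK^2$ by \eqref{Kprop}, we obtain from \eqref{TM1} that
\[
\io\frac{P^4}{\nu^2}\le CR\io fK^2\le CR(\ln R)\,\Pi Y.
\]
This proves \eqref{q2}. In particular $\|q\|_2^2\le CR^2aY\le CY^3$, so \eqref{TM2} yields the first part of \eqref{qK}. The second part follows from it by \eqref{q} and the Cauchy--Schwarz inequality.
\end{proof}

To differentiate along the flow we use $(\nabla u)\dot{\ }=\nabla\dot u-(\nabla u)^2$. In two dimensions this implies
\begin{equation}\label{comm}
\nabla\cdot\dot u=\dot d+d^2-2J,\qquad\curl\dot u=\dot\omega+\omega d,\qquad\dot J+Jd=\N(u,\dot u),
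\end{equation}
and consequently
\begin{equation}\label{graddotu}
\|\nabla\dot u\|_2^2=\|\nabla\cdot\dot u\|_2^2+\|\curl\dot u\|_2^2\le C\D_1+C\|q\|_2^2.
\end{equation}
Furthermore $\dot\nu=-\beta\rho^\beta d$ and $\dot P=-Pd+\rho\dot\theta$. By \eqref{pw} and \eqref{Kprop} we thus have
\begin{equation}\label{dotG}
\dot G=\nu\dot d+r,\qquad r:=-\beta\rho^\beta d^2+Pd-\rho\dot\theta,\qquad\io\frac{r^2}\nu\le C\|q\|_2^2+C\D_2.
\end{equation}

We begin with the mechanical part. Estimating $\io\dot GJ$ directly would cost a factor $R^\beta$, which the mixed term avoids.

\begin{lemma}\label{lem:part1}
There is $C>0$ such that
\[
\ddt\Big(B^2-4\io GJ\Big)+\D_1\le C\D_2+C\|q\|_2^2+CRaY.
\]
\end{lemma}

\begin{proof}
The operator $\mathcal Lf:=f_t+\nabla\cdot(fu)$ satisfies $\mathcal L(\rho f)=\rho\dot f$ and
\[
\mathcal L\partial_if=\partial_i(\dot f+fd)-\partial_j(f\partial_iu_j).
\]
Applying $\mathcal L$ to \eqref{mom} and testing with $\dot u$ therefore gives
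\[
\frac12\ddt B^2\le-\io\dot G\,\nabla\cdot\dot u-\io G\,\N(u,\dot u)-\mu\io\dot\omega\curl\dot u+C\io|\omega||\nabla u||\nabla\dot u|.
\]
By \eqref{comm} we have $\io\dot GJ=\ddt\io GJ-\io G\,\N(u,\dot u)$. Using \eqref{comm} and \eqref{dotG} in the first and third integrals, we arrive at
\begin{align*}
\frac12\ddt\Big(B^2-4\io GJ\Big)+\D_1&\le\io\big(\nu|\dot d|d^2+|r||\dot d|+|r|d^2\big)+3\Big|\io G\,\N(u,\dot u)\Big|\\
&\quad+C\io q\big(|\dot\omega|+|\nabla\dot u|\big).
\end{align*}
Lemma~\ref{lem:wente} and \eqref{ell} bound the middle term by $C\sqrt{Ra}\,B\|\nabla\dot u\|_2$. Since $\nu d^4\le Cq^2$, Young's inequality together with \eqref{graddotu} and \eqref{dotG} shows that the right-hand side is at most $\frac12\D_1+C\D_2+C\|q\|_2^2+CRaB^2$.
\end{proof}

In the thermal part, $\dot\theta$ is controlled only with the weight $\rho$. A second mixed term moves the time derivative onto the heat source.

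\begin{lemma}\label{lem:part2}
For each $\eta>0$ there is $C(\eta)>0$ such that
\[
\ddt\Big(\io|\nabla K|^2-2\io QK\Big)+c_v\D_2\le\eta\D_1+C(\eta)\big(\|q\|_2^2+RaY+aY\ln Y\big).
\]
\end{lemma}

\begin{proof}
We test \eqref{heat} with $2\dot K=2\kappa(\theta)\dot\theta$ and obtain
\begin{equation}\label{p21}
\ddt\Big(\io|\nabla K|^2-2\io QK\Big)+2c_v\D_2=\io\big(d|\nabla K|^2-2\partial_iu_j\,\partial_iK\,\partial_jK\big)-2\io K(\dot Q+Qd).
\end{equation}
By \eqref{heat}, \eqref{Kprop} and \eqref{q},
\begin{equation}\label{DK}
\|\Delta K\|_2^2\le CR\D_2+C\|q\|_2^2.
\end{equation}
The first integral on the right of \eqref{p21} is therefore at most
\[
C\sqrt a\,\|\nabla K\|_4^2\le C\sqrt a\,\|\nabla K\|_2\|\Delta K\|_2\le\frac{c_v}2\D_2+C\|q\|_2^2+CRaY.
\]
For the second, the last expression for $Q$ in \eqref{heat} and \eqref{comm} give
\[
\dot Q+Qd=2\mu\omega\dot\omega+\dot Gd+G\dot d-4\mu\N(u,\dot u)+(\mu\omega^2+Gd)d.
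\]
By \eqref{q} and \eqref{dotG}, it follows that
\[
|\dot Q+Qd|\le C\sqrt q\,\Big(|\dot\omega|+\sqrt\nu\,|\dot d|+\frac{|r|}{\sqrt\nu}+|\nabla\dot u|+q\Big).
\]
Hence \eqref{graddotu}, \eqref{dotG} and \eqref{qK} yield
\[
2\Big|\io K(\dot Q+Qd)\Big|\le C\Big(\io qK^2\Big)^{1/2}\big(\D+\|q\|_2^2\big)^{1/2}\le C\sqrt{aY\ln Y}\,\big(\D+\|q\|_2^2\big)^{1/2},
\]
and Young's inequality finishes the proof.
\end{proof}

Both mixed terms will be dominated by a function of $a$, so we also need the evolution of $a$. The second inequality below is reserved for Section~\ref{sec4}.

\begin{lemma}\label{lem:part3}
We have
\begin{equation}\label{a1}
|a'|\le C\sqrt a\,\big(\D+\|q\|_2^2\big)^{1/2}
\end{equation}
and
\begin{equation}\label{a2}
a'+B^2\lesssim Ra^2+\sqrt{\Pi\,(\D+RaY)}.
\end{equation}
\end{lemma}

\begin{proof}
By the formulas for $\dot\nu$ and $\dot P$,
\begin{equation}\label{a3}
a'=2\io(\mu\omega\dot\omega+\nu d\dot d)+2\io\frac{P\rho\dot\theta}\nu+I_1,\qquad|I_1|\le C\io q|d|\le C\sqrt a\,\|q\|_2.
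\end{equation}
As $\rho\le C\nu$ and $\kappa(\theta)\ge\frac1C$, the second integral is bounded in modulus by $C\sqrt{\Pi\D_2}$. This gives \eqref{a1}.

Testing \eqref{mom} with $\dot u$ and using \eqref{comm}, we find
\[
B^2=-\io(\mu\omega\dot\omega+\nu d\dot d)+\io P\dot d+2\io GJ-\io(\mu\omega^2+Gd)d.
\]
We add twice this identity to \eqref{a3}. Lemma~\ref{lem:wente}, \eqref{ell} and \eqref{q2} then show that
\begin{align*}
a'+2B^2&\le C\sqrt{\Pi\D}+C\sqrt R\,aB+C\sqrt a\,\|q\|_2\\
&\lesssim\sqrt{\Pi\D}+\sqrt R\,aB+\sqrt R\,a^{3/2}+\sqrt{Ra\Pi Y}.
\end{align*}
Young's inequality applied to the term containing $B$ leads to \eqref{a2}.
\end{proof}

A suitable combination of these three lemmas closes.

\begin{lemma}\label{lem:F}
There are $b_1\ge1$, $b_2\ge1$ and $C>0$ such that
\[
\F:=B^2-4\io GJ+b_1\Big(\io|\nabla K|^2-2\io QK\Big)+b_2\,a^2(R+\ln a)
\]
satisfies $\frac12Y\le\F\le CY$ and $\F'\lesssim Ra\F$. Moreover, the functions
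\[
L:=\ln Y\qquad\text{and}\qquad h:=\frac\D Y+Ra
\]
fulfill
\begin{equation}\label{Lh}
\sup_{(0,\tau)}L\lesssim R\qquad\text{and}\qquad\ita h\lesssim R.
\end{equation}
\end{lemma}

\begin{proof}
Let $C_1$ be the constant of Lemma~\ref{lem:part1}, and set $b_1:=\max\{1,\frac{C_1+1}{c_v}\}$. By Lemma~\ref{lem:wente}, \eqref{ell} and \eqref{qK},
\[
4\Big|\io GJ\Big|+2b_1\Big|\io QK\Big|\le Ca\sqrt{(R+\ln Y)Y}\le\frac14Y+C_2a^2(R+\ln Y).
\]
Since $\ln Y\le\frac Y{4C_2a^2}+\ln(4C_2a^2)$, the right-hand side is at most $\frac12Y+C_3a^2(R+\ln a)$. With $b_2:=1+C_3$ we thus have $\frac12Y\le\F\le CY$.

By \eqref{a1} and Young's inequality,
\[
b_2\ddt\big(a^2(R+\ln a)\big)\le3b_2\,a(R+\ln a)|a'|\le\frac14\big(\D+\|q\|_2^2\big)+Ca^3(R+\ln a)^2,
\]
where $a^3(R+\ln a)^2\le aY(R+\ln Y)$. We add the inequality of Lemma~\ref{lem:part1} and $b_1$ times that of Lemma~\ref{lem:part2} with $\eta=\frac1{4b_1}$, and obtain
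\[
\F'+\frac12\D\le C\big(\|q\|_2^2+RaY+aY\ln Y\big).
\]
In view of \eqref{q2} and $\F\ge e^3$, for each $\eps>0$ this implies
\begin{equation}\label{gron}
(\ln\F)'+\frac\D{2\F}\le C(\eps)R^{1+\eps}a+C_4\,a\ln\F,
\end{equation}
with $C_4$ independent of $R$. As $\F(0)\le CR$, Gr\"onwall's lemma and Lemma~\ref{lem:a} give
\[
\ln\F\le\Big(\ln(CR)+C(\eps)R^{1+\eps}\int_0^Ta\Big)\exp\Big(C_4\int_0^Ta\Big)\le C(\eps)R^{1+\eps}.
\]
Hence $L\lesssim R$, and \eqref{gron} turns into $(\ln\F)'+\frac\D{2\F}\lesssim Ra$. This contains the estimate for $\F'$, and an integration yields the one for $h$.
\end{proof}

\section{Integrating the acceleration: A second functional}\label{sec4}
Our next goal is a bound for $\ita B$ with a small power of $R$. We first interpolate $Y$ between the dissipation and the quantities controlled in Section~\ref{sec2}.

\begin{lemma}\label{lem:Y}
We have
\begin{equation}\label{Yint}
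\ita Y^{1/2}L^{-k/2}\lesssim R^{1/2}\qquad\text{and}\qquad\ita Y^{1/2}\lesssim R^2.
\end{equation}
\end{lemma}

\begin{proof}
By the definitions of $h$ and $Y$,
\begin{equation}\label{Y1}
\D+RaY=hY\qquad\text{and}\qquad Ra^2\le a\sqrt{RY}\le\sqrt{ahY}.
\end{equation}
Thus \eqref{a1}, \eqref{a2} and \eqref{q2} give $B^2\lesssim\sqrt{ahY}$. Since $\ln a\le L\lesssim R$, also $a^2(R+\ln a)\lesssim\sqrt{ahY}$.

Next, let $\Gamma:=\io\rho\theta K$. By \eqref{Kprop} we have $\io\frac{\rho K^2}{\kappa(\theta)}\le C\Gamma$. Testing \eqref{heat} with $K$ and using \eqref{qK}, \eqref{Lh} and \eqref{Y1}, we get
\[
\io|\nabla K|^2=-c_v\io\rho\dot\theta K+\io QK\le C\sqrt{\Gamma\D_2}+Ca\sqrt{YL}\lesssim\sqrt{(a+\Gamma)hY}.
\]
Altogether $Y\lesssim\sqrt{(a+\Gamma)hY}$, that is,
\begin{equation}\label{Y2}
Y\lesssim(a+\Gamma)h.
\end{equation}

To estimate $\Gamma$, we write $\Gamma=\io fw^2$ with $f:=\rho\theta\ln^{1+\delta}K$. As $\theta\le CK$, we have $f\le CRK^2$ and hence $\ln(e+f)\le C\ln R\,\ln K$. Moreover, $\ln K\le2L+\ln(1+KY^{-2})$ implies $\ln^kK\le CL^k+CKY^{-2}$. Using \eqref{basic}, \eqref{ell} and $R\le Y$, we deduce
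\[
\io f\ln(e+f)\le C\ln R\io\rho\theta\ln^kK\le C\ln R\,\big(L^k+RY^{-2}\|K\|_2^2\big)\lesssim L^k.
\]
By \eqref{TM1}, $\Gamma\lesssim L^k\|w\|_{1,2}^2$, so that \eqref{Y2} gives
\[
Y^{1/2}L^{-k/2}\lesssim\big(a+\|w\|_{1,2}^2\big)^{1/2}h^{1/2}.
\]
The first claim follows from the Cauchy--Schwarz inequality, Lemmas~\ref{lem:key} and \ref{lem:a}, and \eqref{Lh}. The second follows from the first, because $L\lesssim R$ and $k<3$.
\end{proof}

The logarithmic loss in \eqref{Yint} stems from the temperature. In \eqref{a2}, the quantities $\D$ and $Y$ appear only together with the factor $\Pi$, for which Lemma~\ref{lem:key} provides a logarithmic gain.

\begin{lemma}\label{lem:Pi}
We have $\ita\Pi L^k\lesssim R^{4\sigma}$.
\end{lemma}

\begin{proof}
Let $\eps\in(0,\frac14)$. Where $\theta\ge Y^\eps$ we have $L\le\ell/\eps$, and elsewhere $\frac{P^2}\nu\le CY^\eps\rho\theta$. Therefore
\[
\Pi L^m\le\eps^{-m}\io\frac{P^2}\nu\ell^m+CY^\eps L^m\le\eps^{-m}\io\frac{P^2}\nu\ell^m+C(\eps)\big(Y^{1/2}L^{-k/2}\big)^{4\eps}.
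\]
By Lemma~\ref{lem:key}, H\"older's inequality and \eqref{Yint}, $\ita\Pi L^m\le C(\eps)R^{4\eps}$. This means that $\ita\Pi L^m\lesssim1$. Finally, $L^{k-m}\lesssim R^{4\sigma}$ by \eqref{km} and \eqref{Lh}.
\end{proof}

Adding a small concave function of $\F$ to $a$ lets us offset the loss against the gain.

\begin{lemma}\label{lem:B}
We have $\ita B\lesssim R^{\frac12+\sigma}$.
\end{lemma}

\begin{proof}
Let
\[
g:=R^{-1/2}\F^{1/2}\ln^{-k/2}\F\qquad\text{and}\qquad y:=a+g.
\]
By Lemma~\ref{lem:F}, $g$ is bounded above and below by constant multiples of $R^{-1/2}Y^{1/2}L^{-k/2}$. Lemmas~\ref{lem:a} and \ref{lem:Y} hence give
\begin{equation}\label{yint}
\ita y\lesssim1.
\end{equation}
Since $\ln\F\ge3>k$ and $\F'\lesssim Ra\F$,
\[
g'=\frac12\Big(1-\frac k{\ln\F}\Big)\frac{\F'}\F\,g\lesssim Rag.
\]
Combining this with \eqref{a2} and \eqref{Y1}, we obtain $y'+B^2\lesssim Ray+\sqrt{\Pi hY}$. As $\sqrt Y\le C\sqrt R\,L^{k/2}y$, division by $y$ leads to
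\[
(\ln y)'+\frac{B^2}y\lesssim Ra+\sqrt R\,\sqrt h\,\sqrt{\Pi L^k}.
\]
We integrate, noting that $y\ge e$ and $y(0)\le C$. By Lemma~\ref{lem:a}, \eqref{Lh} and Lemma~\ref{lem:Pi},
\[
\ita\frac{B^2}y\lesssim R+\sqrt R\,\Big(\ita h\Big)^{1/2}\Big(\ita\Pi L^k\Big)^{1/2}\lesssim R^{1+2\sigma}.
\]
The claim follows from this, \eqref{yint} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Pointwise bounds for density and temperature}\label{sec5}
Lemma~\ref{lem:B} controls $G$ in $L^1((0,\tau);W^{1,2}(\Omega))$. In order to pass to $L^\infty(\Omega)$, we need a stronger norm with the same scaling, for which any polynomial bound will do.

\begin{lemma}\label{lem:G4}
We have $\ita\|G\|_{1,4}^{4/5}\le CR^4$.
\end{lemma}

\begin{proof}
By \eqref{mom}, $\io\rho\dot u=0$. The mean value $\overline{\dot u}$ thus satisfies $M|\overline{\dot u}|\le R\|\dot u-\overline{\dot u}\|_2$. Together with the Poincar\'e inequality, \eqref{graddotu} and \eqref{q2}, this gives
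\begin{equation}\label{dotuH1}
\|\dot u\|_{1,2}^2\le CR^2\big(\D+\|q\|_2^2\big)\lesssim R^2hY.
\end{equation}
The boundedness of the Helmholtz projection in $L^4$, applied to \eqref{mom}, shows that
\begin{equation}\label{CZ}
\|\nabla G\|_4+\|\nabla\omega\|_4\le C\|\rho\dot u\|_4.
\end{equation}
We now use \eqref{TM2} for the components of $\dot u$, with $f:=\rho|\dot u|^2$ and $N:=Y$. Since $\|f\|_2^2\le CR^2\|\dot u\|_{1,2}^4$, $R\le Y$ and $h\ge e$, we have $\ln(e+\|f\|_2^2)\le C\ln(hY)$. Recalling \eqref{ell}, we obtain
\[
\|G\|_{1,4}^4\le C\|G\|_{1,2}^4+CR^3\io f|\dot u|^2\lesssim R^5hY^2\ln(hY).
\]
With $x:=hY^{-1/2}$ we have $\ln(hY)=\ln x+\frac32L\le\frac32(1+x)L$, and so
\[
hY^2\ln(hY)\le\frac32(1+x)^2Y^{5/2}L\le\frac32\big(h+Y^{1/2}\big)^5L.
\]
Consequently $\|G\|_{1,4}^{4/5}\lesssim R^{6/5}(h+Y^{1/2})$. By \eqref{Lh} and \eqref{Yint}, the time integral is $\lesssim R^{16/5}$.
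\end{proof}

\begin{lemma}\label{lem:Ginf}
We have $\ita\|G\|_\infty\lesssim R^{1+\sigma}$.
\end{lemma}

\begin{proof}
Let $p>2$ and $\eta:=\frac2{p+4}\in(0,\frac13)$. Two applications of the Gagliardo--Nirenberg inequality give
\[
\|G\|_\infty\le C(p)\|G\|_p^{1-2\eta}\|G\|_{1,4}^{2\eta}\le C(p)\|G\|_2^\eta\|G\|_{1,2}^{1-3\eta}\|G\|_{1,4}^{2\eta}.
\]
Since $\frac\eta2+(1-3\eta)+\frac{5\eta}2=1$, H\"older's inequality yields
\[
\ita\|G\|_\infty\le C(p)\Big(\ita\|G\|_2^2\Big)^{\eta/2}\Big(\ita\|G\|_{1,2}\Big)^{1-3\eta}\Big(\ita\|G\|_{1,4}^{4/5}\Big)^{5\eta/2}.
\]
The first integral is at most $CR^\beta$ by \eqref{q} and Lemma~\ref{lem:a}. The second is $\lesssim R^{1+\sigma}$ by \eqref{ell} and Lemmas~\ref{lem:a} and \ref{lem:B}. The third is at most $CR^4$ by Lemma~\ref{lem:G4}. Hence $\ita\|G\|_\infty\lesssim C(p)R^{1+\sigma+(\frac\beta2+10)\eta}$, and $\eta$ can be made arbitrarily small by taking $p$ large.
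\end{proof}

We can now remove the dependence on $R$.

\begin{lemma}\label{lem:bounds}
There is $C>0$ such that
\[
\frac1C\le\rho\le C,\qquad\frac1C\le\theta\le C\qquad\text{and}\qquad|u|\le C\qquad\text{in }\Omega\times(0,T),
\]
and such that $A:=e+\|G\|_{1,4}+\|\omega\|_{1,4}+\|\theta\|_{1,4}$ satisfies
\begin{equation}\label{A}
\sup_{(0,T)}\|\nabla u\|_4+\int_0^TA^2+\int_0^T\|\nabla\theta\|_4^4\le C.
\end{equation}
\end{lemma}

\begin{proof}
As in \cite{VK}, we consider $\Lambda:=2\mu\ln\rho+\frac1\beta\rho^\beta$, which solves
\begin{equation}\label{Lam}
\dot\Lambda=-\nu d=-G-P.
\end{equation}
Since $P>0$, integration along particle paths gives $\Lambda\le C+\ita\|G\|_\infty$ in $\Omega\times[0,\tau]$. Lemma~\ref{lem:Ginf} thus implies $R^\beta\lesssim R^{1+\sigma}$. By \eqref{sigma}, this means that $R\le C$, independently of $\tau\in(0,T)$.

Letting $\tau\nearrow T$, we infer from \eqref{Lh}, \eqref{q2}, \eqref{DK} and \eqref{dotuH1} that
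\[
\sup_{(0,T)}Y+\int_0^T\big(\|\Delta K\|_2^2+\|\dot u\|_{1,2}^2\big)\le C.
\]
By \eqref{ell}, the functions $G$, $\omega$ and $K$ are bounded in $W^{1,2}(\Omega)$, hence in $L^8(\Omega)$. Since $\theta\le CK$, the same $L^8$ bound holds for $P$, for $d=(G+P)/\nu$, and thus for $\nabla u$. In particular $\|Q\|_4\le C$ on $(0,T)$. Moreover, the oscillation of $u$ is bounded, and so is $u$ itself because $\io\rho|u|\le C$ and $\io\rho=M$. The remaining parts of \eqref{A} follow from \eqref{CZ} and
\[
\|\nabla\theta\|_4^4\le C\|\nabla K\|_4^4\le C\|\nabla K\|_2^2\|\Delta K\|_2^2.
\]
Now \eqref{Lam} gives $\dot\Lambda\ge-CA$, and hence the lower bound for $\rho$.

It remains to bound $\theta$ from above. For $j\ge\|\theta_0\|_\infty$, let $v_j:=(\theta-j)_+$ and $E_j:=\{\theta>j\}\subset\Omega_T:=\Omega\times(0,T)$. We test \eqref{heat} with $v_j$ and use the lower bounds for $\rho$ and $\kappa(\theta)$. By Ladyzhenskaya's inequality,
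\[
\|v_j\|_{L^4(\Omega_T)}^2\le C\sup_{(0,T)}\|v_j\|_2^2+C\int_0^T\|\nabla v_j\|_2^2\le C\int_0^T\!\!\io|Q|v_j\le C\|v_j\|_{L^4(\Omega_T)}|E_j|^{1/2}.
\]
Thus $|E_{j'}|\le C(j'-j)^{-4}|E_j|^2$ for all $j'>j$. Stampacchia's iteration lemma (\cite[Lemma~II.B.1]{KiSt}) shows that $|E_j|=0$ for some finite $j$.
\end{proof}

\section{Higher-order estimates. Proof of Theorem~\ref{thm}}\label{sec6}
What remains follows familiar lines. The gradient of the density is treated as in \cite{HL16}, by means of the Beale--Kato--Majda type inequality (\cite{BKM,HL16})
\begin{equation}\label{BKM}
\|\nabla u\|_\infty\le C\big(1+\|d\|_\infty+\|\omega\|_\infty\big)\ln\big(e+\|\nabla^2u\|_4\big).
\end{equation}

\begin{lemma}\label{lem:gradrho}
We have $\sup_{(0,T)}\|\nabla\rho\|_4+\int_0^T\|\nabla u\|_\infty^2\le C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bounds}, $|\nabla\rho|$ and $|\nabla\Lambda|$ are comparable. Differentiating \eqref{Lam}, we find
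\[
\ddt\io|\nabla\Lambda|^4\le C\|\nabla u\|_\infty\io|\nabla\Lambda|^4+C\io|\nabla\Lambda|^3\big(|\nabla G|+|\nabla\theta|+|\nabla\Lambda|\big).
\]
Hence $z:=\ln(e+\|\nabla\Lambda\|_4^4)$ satisfies $z'\le C(\|\nabla u\|_\infty+A)$. From $d=(G+P)/\nu$ and $W^{1,4}(\Omega)\hookrightarrow L^\infty(\Omega)$ we obtain $\|d\|_\infty+\|\omega\|_\infty\le CA$ and
\begin{equation}\label{D2u}
\|\nabla^2u\|_4\le C\big(\|\nabla d\|_4+\|\nabla\omega\|_4\big)\le CA\big(1+\|\nabla\Lambda\|_4\big).
\end{equation}
By \eqref{BKM}, $z'\le CA(z+\ln A)\le CA^2z$, so that $z$ is bounded thanks to \eqref{A}. Returning to \eqref{D2u}, we see that $\|\nabla u\|_\infty\le C\|\nabla^2u\|_4\le CA$.
\end{proof}

\begin{lemma}\label{lem:H3}
We have $\sup_{(0,T)}\|(\rho,u,\theta)\|_{3,2}\le C$.
\end{lemma}

\begin{proof}
Let $V:=(\rho,u,\theta)$, $U:=(u,\theta)$ and $\zeta:=(\mu+\rho^\beta)/\rho$. We rewrite the last two equations of the system as
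\begin{align*}
u_t&=\frac\mu\rho\Delta u+\zeta\nabla d-(u\cdot\nabla)u+\Big(\beta\rho^{\beta-2}d-\frac\theta\rho\Big)\nabla\rho-\nabla\theta,\\
\theta_t&=\frac{\kappa(\theta)}{c_v\rho}\Delta\theta-u\cdot\nabla\theta+\frac{\kappa'(\theta)|\nabla\theta|^2+Q}{c_v\rho}.
\end{align*}
Let $n\in\{2,3\}$, and let $\partial$ be a spatial derivative of order $n-1$. By Lemma~\ref{lem:bounds}, $V$ takes its values in a compact subset of $(0,\infty)\times\mathbb R^2\times(0,\infty)$. Therefore
\[
\Big|\partial u_t-\frac\mu\rho\Delta\partial u-\zeta\nabla\partial d\Big|+\Big|\partial\theta_t-\frac{\kappa(\theta)}{c_v\rho}\Delta\partial\theta\Big|+\big|(\nabla\partial\rho)\dot{\ }+\rho\nabla\partial d\big|\le CH_n,
\]
where
\begin{gather*}
H_n:=(1+|\nabla u|)|\nabla^n\rho|+(1+|\nabla V|)|\nabla^nU|+S_n,\\
S_2:=1+|\nabla V|^3,\qquad S_3:=1+|\nabla V|^4+|\nabla^2V|^2.
\end{gather*}
We test the three relations with $-\Delta\partial u$, $-\Delta\partial\theta$ and $\nabla\partial\rho$, respectively. In the first one we use
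\[
\io\zeta\nabla\partial d\cdot\Delta\partial u=\io\zeta|\nabla\partial d|^2-\io\partial d\,\nabla\zeta\cdot\nabla^\perp\partial\omega\ge-C\|H_n\|_2\|\nabla^{n+1}u\|_2.
\]
After summation over $\partial$ and an application of Young's inequality, $e_n:=1+\|\nabla^nV\|_2^2$ satisfies
\[
e_n'+\frac1C\|\nabla^{n+1}U\|_2^2\le C\|H_n\|_2^2+Ce_n.
\]
Since $\big\||\nabla V||\nabla^nU|\big\|_2^2\le C\|\nabla V\|_4^2\|\nabla^nU\|_2\|\nabla^{n+1}U\|_2$, it follows that
\[
e_n'\le C\big(1+\|\nabla u\|_\infty^2+\|\nabla V\|_4^4\big)e_n+C\|S_n\|_2^2.
\]
The factor in parentheses is integrable over $(0,T)$ by \eqref{A} and Lemma~\ref{lem:gradrho}. The Gagliardo--Nirenberg inequality gives
\[
\|S_2\|_2^2\le C+C\|\nabla V\|_4^4\,e_2\qquad\text{and}\qquad\|S_3\|_2^2\le Ce_2^4+Ce_2e_3.
\]
Gr\"onwall's lemma thus bounds first $e_2$ and then $e_3$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm}}]
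Suppose that $T_{\max}$ in Lemma~\ref{lem:loc} is finite. Then we may take $T=T_{\max}$, and Lemmas~\ref{lem:bounds} and \ref{lem:H3} contradict \eqref{ext}. Hence $T_{\max}=\infty$. Uniqueness is part of Lemma~\ref{lem:loc}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor}}]
The function $\xi\mapsto\kappa_0+\kappa_1\xi^b$ is smooth, positive and increasing on $(0,\infty)$, and \eqref{hyp} holds with $s=4$ for every $\beta>1$.
\end{proof}

\end{document}
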